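\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\real{\mathbb{R}}
\def\complex{\mathbb{C}}
\def\TT{\mathbb{T}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\BB{\mathcal{B}}
\def\RR{\mathcal{R}}
\def\KK{\mathcal{K}}
\def\NN{\mathcal{N}}
\def\supp{\operatorname{supp}}
\def\tr{\operatorname{tr}}

\begin{document}
\title[Resonances and natural boundary for quadratic maps]
{Resonances and natural boundary for the zeta function of
typical Collet--Eckmann quadratic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the critical value of $f(x)=t-x^2$ has Lyapunov exponent
$\chi>0$, then the zeta function with weight $1/|f'|$ and the correlation
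functions of smooth observables extend meromorphically to the disc
$$|z|<e^{\chi/2}.$$
For almost every $t$ without an attracting cycle, the boundary of this disc
is a natural boundary of the zeta function. For almost every such $t$ which is
not renormalisable, the resonances of the SRB measure are exactly the zeros of
the dynamical determinant, and we obtain the exact rate of decay of
correlations from the periodic orbits.
\end{abstract}
\maketitle

\section{Introduction and statement of the theorems}

Given a chaotic map $f$ with an SRB measure, one would like to read the mixing
properties of this measure off the periodic orbits. For smooth expanding maps,
Ruelle \cite{Ru76,Ru90} showed that this is possible. The zeta function with
weight $1/|f'|$ is a quotient of entire determinants, and the zeros of the
denominator are the \emph{resonances} \cite{Ru86}, that is, the poles of the
generating functions of correlations. For $S$-unimodal Collet--Eckmann maps,
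Keller and Nowicki \cite{KN} continued the zeta function to a disc of radius
$\min\{\lambda_\eta,\lambda_c^{1/2},\lambda_{per}^{1/2}\}$. Here the three
constants measure the expansion on monotonicity intervals, along the critical
orbit, and along the least expanding cycles. Baladi and Smania \cite{BS1} used
the leading pole to prove that the SRB measure varies analytically in
holomorphic families without bifurcations. Avila and Moreira \cite[\S1.1]{AM2}
posed the problem of showing that, for a typical nonrenormalisable map, the
first nontrivial pole gives the exact rate of decay of correlations of smooth
observables. There is no reason for the Keller--Nowicki disc to contain such a
pole, so one must first find out how far the zeta function extends.

Determinants with holomorphic weights have been continued further when the
critical orbit is finite \cite{BJR}. In the other direction, natural boundaries
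are known for unweighted zeta functions (by kneading theory \cite{MT} and a
theorem of Szeg\H{o}), for random zeta functions \cite{Bu,NS}, and for
susceptibility functions of piecewise expanding maps \cite{BMS}; see also
\cite{BCJ} for the essential spectrum created by discontinuities. In this paper
we determine the exact domain of existence of the weighted zeta function for
almost every chaotic quadratic map, and we identify all the resonances.

Here is the setting. For $0<t\le2$, the map $f=f_t:x\mapsto t-x^2$ preserves
$I=[-b,b]$, where $b=(1+\sqrt{1+4t})/2$. Put $c_n=f^n(0)$ and
$D_n=(f^{n-1})'(c_1)$. Our basic assumption is that the following limit exists
and is positive:
\begin{equation}\label{H}
\chi=\lim_{n\to\infty}\frac1n\log|D_n|>0\,.
\end{equation}
Then $f$ is Collet--Eckmann. Its cycles are repelling, the preimages of $0$ are
dense in $I$, and it has a unique absolutely continuous invariant probability
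$\mu$. This measure is ergodic and its support contains a neighbourhood of $0$
(see \cite{MS}). We call $f$ \emph{typical} if (\ref{H}) holds and
$\frac1n\sum_{j=1}^n\delta_{c_j}\to\mu$. By Avila and Moreira
(\cite{AM1} and \cite[Theorem B, Corollary 1.1]{AM2}), for Lebesgue almost every
$t$, either $f_t$ has an attracting cycle, or $f_t$ is typical and
$\chi=\int\log|f'|\,d\mu$.

Write $\Lambda=(f^n)'(x)$ for the multiplier of a fixed point $x$ of $f^n$. For
$\beta\in\complex$, $j\in\{0,1\}$ and small $z$, set
\begin{align}
\label{zeta}
\zeta(z,\beta)&=\exp\sum_{n\ge1}\frac{z^n}{n}
\sum_{x\in I:\,f^n(x)=x}|\Lambda|^{-\beta}\,,\\
\label{det}
d_j(z,\beta)&=\exp\biggl(-\sum_{n\ge1}\frac{z^n}{n}
\sum_{x\in I:\,f^n(x)=x}
\frac{|\Lambda|^{-\beta}\Lambda^{-j}}{1-\Lambda^{-1}}\biggr)\,,
\end{align}
so that $\zeta=d_1/d_0$. The SRB measure corresponds to $\beta=1$, and
$d(z)=d_0(z,1)$ is the usual dynamical determinant, with weights
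$1/|1-\Lambda|$. For $\psi,\varphi\in C^\infty(I)$, let
$$
C_n(\psi,\varphi)=\int\psi\cdot\varphi\circ f^n\,d\mu\,,\qquad
\widehat C_{\psi,\varphi}(z)=\sum_{n\ge0}C_n(\psi,\varphi)z^n\,.
$$

\begin{theorem}\label{ext}
Assume (\ref{H}). Then $d_j$ extends holomorphically to
$$
\Omega_j=\{(z,\beta)\in\complex^2\mid |z|<e^{(\Re\beta+j)\chi/2}\}\,,
$$
so that $\zeta$ extends meromorphically to $\Omega_0$. For all
$\psi,\varphi\in C^\infty(I)$, the function $\widehat C_{\psi,\varphi}$ extends
meromorphically to $|z|<e^{\chi/2}$, and its poles are zeros of $d$.
\end{theorem}

Thus weakly repelling cycles are no obstruction. The next theorem says that the
critical orbit is one. A circle is called a \emph{natural boundary} if there is
no meromorphic extension across any of its points.

\begin{theorem}\label{nat}
Fix $\beta\in\real$. For almost every $t$ such that $f_t$ has no attracting
cycle, the circle $|z|=e^{\beta\chi/2}$ is a natural boundary of
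$\zeta(\cdot,\beta)$ and of $d_0(\cdot,\beta)$.
\end{theorem}

In particular, the Taylor series of $d$ (the ``cycle expansion'') almost surely
has radius of convergence exactly $e^{\chi/2}$.

\begin{theorem}\label{rate}
Let $f$ be typical and not renormalisable. For $(\psi,\varphi)$ in a residual
subset of $C^\infty(I)^2$, the poles of $\widehat C_{\psi,\varphi}$ in
$|z|<e^{\chi/2}$ are exactly the zeros of $d$, and $|z|=e^{\chi/2}$ is a natural
boundary of $\widehat C_{\psi,\varphi}$. Moreover, setting
$$
R_*=\min\bigl(\{e^{\chi/2}\}\cup\{|z|\mid d(z)=0,\ z\ne1\}\bigr)\,,
$$
we have
$$
\limsup_{n\to\infty}
\Bigl|C_n(\psi,\varphi)-\int\psi\,d\mu\int\varphi\,d\mu\Bigr|^{1/n}\le\frac1{R_*}
$$
for all $\psi,\varphi\in C^\infty(I)$, with equality on the residual set.
\end{theorem}

Theorem~\ref{rate} solves the problem of Avila and Moreira for the quadratic
family, with two amendments. First, the natural boundary is counted as a
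singularity: we do not know whether $d$ always has a zero other than $1$.
Second, the answer is given in terms of $d$. Every pole of $\zeta(\cdot,1)$ is a
zero of $d$, hence a resonance. A zero of $d$ is a pole of $\zeta(\cdot,1)$
unless it is also a zero of $d_1(\cdot,1)$. This cannot happen in the disc of
convergence of the series in (\ref{zeta}) for $\beta=2$, but we have not
excluded it elsewhere.

To prove Theorem~\ref{ext}, we jump over the bound periods of Benedicks and
Carleson \cite{BC} with smooth cutoffs, an idea taken from the towers of
\cite{BS2}. The resulting operator has a determinant in the sense of Ruelle
\cite{Ru90}, and it counts each cycle of $f$ with exactly the right weight. For
Theorem~\ref{nat}, a continuation across an arc would force an exponentially
accurate linear relation between the periodic orbit sums. Near a density point
of parameters satisfying this relation, all cycles of period at most $N$ move
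holomorphically, except for one pair which is born in a saddle-node. The Remez
inequality shows that the relation cannot hold on both sides of this
bifurcation. The natural boundary in Theorem~\ref{rate} comes from the square
root singularities along the critical orbit, studied by Ruelle \cite{Ru09} in
the nonrecurrent case.

\section{Proof of Theorem \ref{ext}}\label{s2}

We assume (\ref{H}) from now on. Since $D_{n+1}=-2c_nD_n$, we have
$|c_n|=e^{o(n)}$. Put
$$
a=\sum_{j\ge1}\frac1{|D_j|}\,,\qquad \tau_k=\sum_{j=1}^k\frac1{D_j}\,,\qquad
S_k=\sum_{j=1}^{k-1}\Bigl|\frac{D_j}{c_j}\Bigr|=e^{k\chi+o(k)}\,.
$$
In view of Section~\ref{s3}, the first estimates allow for a complex
perturbation $s$ of the parameter. The quantities $c_j$ and $D_j$ always refer
to $f=f_t$.

\begin{lemma}\label{bind}
Let $x,s\in\complex$, $x_j=f_{t+s}^j(x)$ and $\rho=|x|^2+a|s|$. If
$\rho S_k\le1/8$, then $|x_j-c_j|\le|c_j|/4$ for $1\le j<k$, and
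$$
\Bigl|\frac{x_k-c_k}{D_k}-(\tau_ks-x^2)\Bigr|\le2\rho^2S_k\,,\qquad
\Bigl|\frac{(f_{t+s}^{k-1})'(x_1)}{D_k}-1\Bigr|\le3\rho S_k\,.
$$
\end{lemma}

\begin{proof}
The numbers $v_j=(x_j-c_j)/D_j$ satisfy $v_1=s-x^2$ and
$$v_{j+1}=v_j+\frac{s}{D_{j+1}}+\frac{D_j}{2c_j}v_j^2\,.$$
By induction, $|v_j-(\tau_js-x^2)|\le2\rho^2S_j$ and $|v_j|\le2\rho$ for
$j\le k$. Therefore $\sum_{1\le j<k}|x_j/c_j-1|\le2\rho S_k\le1/4$. Finally,
$(f_{t+s}^{k-1})'(x_1)/D_k=\prod_{1\le j<k}x_j/c_j$.
\end{proof}

Choose a nondecreasing sequence $\omega(k)=o(k)$ such that the radii
$r_k=e^{-k\chi/2-\omega(k)}$ satisfy $64r_{k-1}^2S_{k+1}\le1$ for all $k\ge1$.
If $|x|\le2r_{k-1}$ and $a|s|\le|x|^2$, the lemma gives
\begin{equation}\label{bound}
|x_j-c_j|\le|c_j|/4\quad(1\le j\le k)\,,\qquad
|xD_k|\le|(f_{t+s}^k)'(x)|\le3|xD_k|\,.
\end{equation}
Let $k_0$ be a large integer and $\delta=r_{k_0}/4$. The sets
$$
V_1=\{|x|\ge\delta\}\,,\qquad V_k=\{r_k/4\le|x|\le2r_{k-1}\}\quad(k>k_0)
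$$
cover $\complex\setminus\{0\}$. Since $k_0$ is large,
$4r_{k-1}\le\min_{1\le j\le k}|c_j|$ for $k>k_0$. Hence
\begin{equation}\label{noskip}
|f^j(x)|>|x|\qquad\text{for }k>k_0,\ x\in V_k,\ 1\le j\le k\,.
\end{equation}

\begin{definition}
A word $(k_1,\dots,k_m)$, with letters in $\{1\}\cup\{k>k_0\}$, is
\emph{admissible} for the orbit $(x_j)$ if $x_{k_1+\dots+k_{i-1}}\in V_{k_i}$
for all $i$. Its \emph{duration} is $k_1+\dots+k_m$.
\end{definition}

The following proposition is proved in Appendix~\ref{appA}.

\begin{proposition}\label{exp}
For each large $k_0$ there are $c,s_0>0$ and $\lambda>1$ with the following
property. Let $|s|\le s_0$, and let $(x_j)$ be a bounded orbit of $f_{t+s}$ with
$|x_j|^2\ge a|s|$ for all $j$. If it has an admissible word of duration $n$,
then $|(f^n_{t+s})'(x_0)|\ge c\lambda^n$. For $s=0$ the same holds for all real
orbits.
\end{proposition}

In particular, $|\Lambda|\ge\lambda^n$ in (\ref{zeta}) and (\ref{det}), and
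these series converge for small $z$.

\begin{proof}[Proof of Theorem \ref{ext}]
\emph{The operators.} Let $\kappa$ be an even $C^\infty$ function,
nonincreasing on $\real_+$, equal to $1$ on $[-1/2,1/2]$ and supported in
$(-1,1)$. Put $\xi_0(x)=\kappa(x/4)$ and, for $k\ge1$,
$$
\hat r_k=r_{\max(k,k_0)}\,,\qquad \xi_k(x)=\kappa(x/\hat r_k)\,,\qquad
\theta_k=\xi_{k-1}-\xi_k\ge0\,.
$$
Then $\sum_k\theta_k=1$ on $I\setminus\{0\}$. We have $\theta_k=0$ for
$2\le k\le k_0$, and we ignore these indices. Otherwise $\theta_k$ is supported
in $\pm J_k$, where $J_1=[2\delta,4]$ and $J_k=[r_k/2,r_{k-1}]$. Let
$g_{k,\pm}$ be the inverse of $f^k|_{\pm J_k}$, and define
$$
\MM u=\sum_{k,\pm}z^k\,G_{k,\pm}\cdot u\circ g_{k,\pm}\,,\qquad
G_{k,\pm}=(\theta_k\circ g_{k,\pm})\,|g_{k,\pm}'|^\beta\,(g_{k,\pm}')^j\,.
$$
The weights, extended by zero, are smooth. All the intervals involved lie in
$[-16,16]$, and we let $\MM$ act on the circle $\TT$ obtained by gluing the ends
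of $[-20,20]$.

We estimate the terms with $k>k_0$. Write $f^k(x)=F(x^2)$. By
Lemma~\ref{bind}, $|F'/D_k+1|\le1/2$ on the disc of radius $4r_{k-1}^2$ about
$0$. So, for $x\in J_k$, the map $F$ sends $B(x^2,r_k^2/8)$ univalently over the
disc $B(f^k(x),|D_k|r_k^2/16)$, whose radius is $e^{o(k)}$. On this disc,
$g=g_{k,\pm}=\pm\sqrt{F^{-1}}$ is holomorphic with values in $V_k$. There,
$|g'|=e^{-k\chi/2+o(k)}$, the argument of $g'$ varies by less than $\pi$, and
$|f^i\circ g|\le3$ for $0\le i\le k$. For each $\ell$, the Cauchy estimates give
\begin{equation}\label{cauchy}
\max_{0\le i\le k}\|f^i\circ g_{k,\pm}\|_{C^\ell}\le e^{o(k)}\,,\qquad
\|G_{k,\pm}\|_{C^\ell}\le e^{-k(\Re\beta+j)\chi/2+o(k)}\,,
\end{equation}
locally uniformly in $\beta$. (For the factor $\theta_k\circ g$, use
$|g|/r_k\le e^{o(k)}$.)

\emph{A coordinate in which all branches contract.} Take continuous functions
$\eta_k:\real\to[0,1]$, equal to $1$ on $\pm J_k$ and supported in $V_k$. Set
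$$
W(x)=\sup_{(k_1,\dots,k_m)}\ \prod_{i=1}^m
\frac{\sqrt\lambda\,\eta_{k_i}}{|(f^{k_i})'|}
\bigl(f^{k_1+\dots+k_{i-1}}(x)\bigr)\,,
$$
where the empty word contributes $1$. By Proposition~\ref{exp}, a word of
duration $n$ contributes a continuous function bounded by
$c^{-1}\lambda^{-n/2}$. Thus $W\ge1$ is continuous. By construction,
$|(f^k)'|\,W\ge\sqrt\lambda\,W\circ f^k$ on $\pm J_k$. Approximate $W$ uniformly
on $[-16,16]$ by a smooth positive function $\widetilde W$ on $\TT$. In the
coordinate $\int dx/\widetilde W$ we then have
$|g_{k,\pm}'|\le\lambda^{-1/4}$ for all $k$.

By this bound and (\ref{cauchy}), Theorem~\ref{ruelle} of Appendix~\ref{appB}
applies on each domain
$\{|\beta|<1/\epsilon,\ |z|<e^{(\Re\beta+j)\chi/2-\epsilon}\}$. To continue
$d_j$ to $\Omega_j$, it remains to check that, for small $z$,
\begin{equation}\label{traces}
d_j(z,\beta)=\exp\Bigl(-\sum_{m\ge1}\frac1m\tr^\flat\MM^m\Bigr)\,.
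\end{equation}

\emph{The traces.} The terms of $\tr^\flat\MM^m$ correspond to the closed paths
$(x;k_1,\dots,k_m)$, where $x\in I$ is fixed by $f^n$ and $n=\sum k_i$. Let
$y_i=f^{k_1+\dots+k_{i-1}}(x)$, for $1\le i\le m$, be the vertices of the path.
The corresponding term is
$$
z^n\,\frac{|\Lambda|^{-\beta}\Lambda^{-j}}{1-\Lambda^{-1}}
\prod_{i=1}^m\theta_{k_i}(y_i)\,.
$$
Fix a cycle of exact period $p$, and let $n=qp$. We must show that the sum of
$m^{-1}\prod\theta_{k_i}(y_i)$ over all closed paths of duration $n$ on this
cycle is $1/q$.

Let $x_*$ be the point of the cycle closest to $0$. By (\ref{noskip}), no jump
passes over $x_*$, so exactly $q$ of the $m$ vertices are equal to $x_*$. By
invariance under cyclic shifts, our sum is $1/q$ times the sum of
$\prod\theta_{k_i}(y_i)$ over the paths of duration $n$ starting at $x_*$. Now
consider the Markov chain which starts at $x_*$ and jumps from $y$ to $f^k(y)$,
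in time $k$, with probability $\theta_k(y)$. The last sum is the probability
that one of its jumps ends at time $n$. This is $1$, again because no jump
passes over $x_*$. We have proved (\ref{traces}). Since $m\le n$, for small $z$
the series in (\ref{traces}) converges absolutely, even with an extra factor
$2^m$.

\emph{The correlations.} Take $\beta=1$ and $j=0$, and write $\MM_z$ for $\MM$.
We work in an arbitrary disc $|z|<R$ with $1<R<e^{\chi/2}$, on the Sobolev space
$H^\ell=H^\ell(\TT)$ with $\ell$ large. Let $\LL u$ be the density of
$f_*(\xi_0u\,dx)$, and put
$$
\BB_zu=u+\sum_{k\ge1}z^k\LL^k(\xi_ku)\,.
$$
The operator $\BB_z:H^\ell\to L^1$ is holomorphic in $z$, and telescoping gives
$(1-z\LL)\BB_z=1-\MM_z$. So
\begin{equation}\label{res}
\RR(z)=\BB_z(1-\MM_z)^{-1}:H^\ell\to L^1
\end{equation}
is a meromorphic continuation of $\sum_nz^n\LL^n$, and its poles are zeros
of $d$.

The operator $\MM_1$ is a weak contraction of $L^1$, and its essential spectral
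radius on $H^\ell$ is less than $1$. It therefore has no spectrum outside the
closed unit disc and no Jordan block on the unit circle, so its Ces\`aro
averages converge on $H^\ell$, for every large $\ell$. It also preserves the
probability densities supported in $I$. Thus it has a nonzero $C^\infty$ fixed
point $h\ge0$ supported in $I$. Then $\LL\BB_1h=\BB_1h$, and after normalising
$h$ we get
\begin{equation}\label{mu}
\mu=\sum_{k\ge0}f^k_*(\xi_kh\,dx)\,.
\end{equation}
Insert (\ref{mu}) in $C_n$ and use $\xi_k=\xi_{k+n}+\sum_{k<m\le k+n}\theta_m$.
For small $z$, this gives
\begin{equation}\label{corr}
\widehat C_{\psi,\varphi}(z)=
\sum_{k,n\ge0}z^n\int\psi\circ f^k\cdot\varphi\circ f^{k+n}\,\xi_{k+n}h\,dx
+\int\varphi\,\RR(z)u_z(\psi)\,dx\,,
\end{equation}
where
\begin{equation}\label{uz}
u_z(\psi)=\sum_{0\le k<m}z^{m-k}\LL^m(\theta_mh\cdot\psi\circ f^k)\,.
\end{equation}
The first sum in (\ref{corr}) converges for $|z|<e^{\chi/2}$, because
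$\int\xi_k\,dx\le2\hat r_k$ for $k\ge1$. By (\ref{cauchy}),
\begin{equation}\label{uzb}
\|\LL^m(\theta_mh\cdot\psi\circ f^k)\|_{H^\ell}\le
e^{-m\chi/2+o(m)}\|\psi\|_{C^\ell}\qquad(0\le k<m)\,.
\end{equation}
So $u_z(\psi)\in H^\ell$ is holomorphic in the same disc, and the theorem
follows.
\end{proof}

\section{Proof of Theorem \ref{nat}}\label{s3}

For a monic polynomial $q$ of degree $m\ge1$ and $N\ge0$, write
$$
w^{N-m\lfloor N/m\rfloor}q(w)^{\lfloor N/m\rfloor}=\sum_{n=0}^Nb_{N,n}w^n\,.
$$
Then $b_{N,N}=1$ and $\sum_n|b_{N,n}|\le C_q^N$ for some constant $C_q$. The
following lemma is a form of an argument of P\'olya \cite{Po}.

\begin{lemma}\label{polya}
Assume that $\sum A_nz^n$ converges near $0$ and extends meromorphically to
$|z|<R$, and that $|z|=R$ is not a natural boundary. Then there are a monic $q$
with coefficients in $\mathbb Q[i]$, a rational $0<\varrho<1/R$, and an integer
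$C$ such that
\begin{equation}\label{rel}
\Bigl|\sum_{n=0}^Nb_{N,n}A_n\Bigr|\le C\varrho^N\,,\qquad\forall N\ge0\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $G(w)=\sum A_nw^{-n-1}$ is meromorphic outside a set $K_0$, obtained
from $\{|w|\le1/R\}$ by removing a small open disc centred on the boundary. The
logarithmic capacity of $K_0$ is less than $1/R$. Adding the countably many
poles of $G$, we get a compact set $K$ of the same capacity. Since capacity
equals the Chebyshev constant \cite[\S5.5]{Ra}, there are $q$ and $\varrho<1/R$
with $|q|<\varrho^m$ on $K$, and we may take them rational. The sum in
(\ref{rel}) is the integral of $(2\pi i)^{-1}G(w)\sum_nb_{N,n}w^n$ over a fixed
contour surrounding $K$ in $\{|q|<\varrho^m\}$.
\end{proof}

We use two more published results. Levin \cite{Le} proved that, if
$\sum|D_j|^{-1}<\infty$, then
$$\tau=\sum_{j\ge1}1/D_j\ne0\,.$$
The Remez inequality \cite[Theorem 5.1.1]{BE} implies the following. If a
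polynomial of degree at most $n$ is bounded by $1$ on a subset of an interval
$J$ of measure at least $(1-\epsilon)|J|$, then it is bounded on $J$ by
$\bigl((1+\sqrt\epsilon)/(1-\sqrt\epsilon)\bigr)^n$.

\begin{proof}[Proof of Theorem \ref{nat}]
Since $d_1(\cdot,\beta)$ extends to a larger disc, it is enough to consider
$\zeta$. Let $T_n(t)$ be the inner sum in (\ref{zeta}) for $f_t$, and $T_0=0$,
so that $z\partial_z\zeta/\zeta=\sum T_n(t)z^n$. Fix one of the countably many
triples $(q,\varrho,C)$. Let $E$ be the Borel set of those $t$ such that $f_t$
is typical, $\varrho<e^{-\beta\chi(t)/2}$, and (\ref{rel}) holds with
$A_n=T_n(t)$. By Lemma~\ref{polya}, it suffices to show that $E$ has measure
zero. Assume for a contradiction that $t\in E$ is a density point of $E$.

\emph{Closest returns.} The critical point of $f=f_t$ is recurrent and not
periodic. In what follows, $N$ tends to infinity along the times such that
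$|c_N|<|c_j|$ for $1\le j<N$. Then $c_N\to0$. Set
$\sigma=|c_N/D_N|=e^{-N\chi+o(N)}$. We claim that
\begin{equation}\label{good}
\sigma S_N\to0\,.
\end{equation}
By (\ref{noskip}), no admissible jump from $c_i$, with $1\le i<N$, passes over
time $N$. So the orbit of $c_{N-m}$ has an admissible word of duration $m$, and
Proposition~\ref{exp} gives
$$
\sigma S_N=\sum_{m=1}^{N-1}\frac{|c_N/c_{N-m}|}{|(f^m)'(c_{N-m})|}
\le c^{-1}\sum_{m=1}^{N-1}\lambda^{-m}\Bigl|\frac{c_N}{c_{N-m}}\Bigr|\,.
$$
The ratios are at most $1$. For fixed $m$, the points $c_{N-m}$ stay away from
$0$, because $f^m(c_{N-m})\to0\ne c_m$. Dominated convergence gives
(\ref{good}).

\emph{The saddle-node.} For complex $|w|<4$, put
$$s(w)=(\sigma w-c_N/D_N)/\tau\,,\qquad F_w=f_{t+s(w)}\,.$$
Let $K_1=\max\{3,(5a/|\tau|)^{1/2}\}$ and $\Delta=\{|x|\le K_1\sqrt\sigma\}$.
Note that $a|s(w)|\le K_1^2\sigma$. By (\ref{good}), Lemma~\ref{bind} applies
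with $k=N$ to all $x=\sqrt\sigma X\in\Delta$. Since
$\sigma D_N^2=|c_ND_N|\to\infty$, we get, uniformly in $w$ and $X$,
\begin{equation}\label{sn}
\frac{F_w^N(x)-x}{\sigma D_N}=w-X^2+o(1)\,,\qquad
(F_w^N)'(x)=-2\sqrt\sigma D_NX(1+o(1))\,.
\end{equation}
Also, $|F_w^j(x)|\ge3|c_N|/4>K_1\sqrt\sigma$ for $1\le j<N$, so $\Delta$ contains
no periodic point of period less than $N$. By Rouch\'e's theorem, $F_w^N$ has
two fixed points in $\Delta$, counted with multiplicity, and none on
$\partial\Delta$.

Fix a small $\eta>0$, and let $w$ be real with $\eta\le|w|\le1$. For large $N$
the two fixed points are simple, with $X=\pm\sqrt w+o(1)$. If $w<0$, their cycles
contain no real point. If $w>0$, they are real by symmetry and lie on two
distinct cycles of period $N$. By (\ref{sn}), these cycles contribute
\begin{equation}\label{jump}
2N\,|4wc_ND_N|^{-\beta/2}(1+o(1))=e^{-N\beta\chi/2+o(N)}
\end{equation}
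to $T_N(t+s(w))$, uniformly in $w\in[\eta,1]$.

\emph{The other cycles.} For $n\le N$, consider the pairs $(w,x)$ such that
$|w|<4$, $F_w^n(x)=x$, and the orbit of $x$ avoids $\Delta$. No cycle of period
at most $N$ meets $\partial\Delta$, so these pairs form an open and closed subset
of the curve $\{F_w^n(x)=x\}$. The corresponding cycles are repelling, by
Proposition~\ref{exp}. This subset is therefore an unbranched covering of the
disc $|w|<4$, that is, a disjoint union of at most $2^n$ holomorphic graphs.

By symmetry, a graph which is real at one real $w$ is real at all real $w$.
Along such a graph, the multiplier $\Lambda(w)$ is holomorphic, satisfies
$1<|\Lambda|\le5^n$, and has constant sign for real $w$. So $|\Lambda|^{-\beta}$
extends holomorphically from $(-4,4)$ to the disc, with modulus at most
$5^{|\beta|n}$. Let $\widetilde T_n(w)$ be the sum of these extensions, and put
$$P_N(w)=\sum_{n=1}^Nb_{N,n}\widetilde T_n(w)\,.$$
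Then $|P_N|\le C_1^N$ on $|w|<4$, for some constant $C_1$. Hence there is an
integer $K_2$, independent of $N$ and $\eta$, such that the Taylor polynomial of
$P_N$ of degree $K_2N$ differs from $P_N$ by at most $\varrho^N$ on $[-1,1]$.

\emph{The contradiction.} Since $t$ is a density point, the measure of
$$E_N=\{w\in[-1,1]\mid t+s(w)\in E\}$$
tends to $2$. On $E_N\cap[-1,-\eta]$ we have $T_n(t+s(w))=\widetilde T_n(w)$ for
all $n\le N$, so $|P_N|\le C\varrho^N$ there. The Remez inequality on
$[-1,2\eta]$, with $\epsilon=4\eta$, gives for large $N$
\begin{equation}\label{remez}
\sup_{[-1,2\eta]}|P_N|\le(C+2)\,\varrho^N
\Bigl(\frac{1+2\sqrt\eta}{1-2\sqrt\eta}\Bigr)^{K_2N}\,.
\end{equation}
For large $N$ there is also a point $w\in E_N\cap[\eta,2\eta]$. By (\ref{rel}),
(\ref{jump}) and $b_{N,N}=1$, it satisfies
$|P_N(w)|\ge e^{-N\beta\chi/2+o(N)}-C\varrho^N$. Since
$\varrho<e^{-\beta\chi/2}$, this contradicts (\ref{remez}) if $\eta$ is small
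enough.
\end{proof}

\section{Proof of Theorem \ref{rate}}\label{s4}

Since $f$ is not renormalisable and has neither attracting cycles nor wandering
intervals, it is topologically exact on $I_0=[c_2,c_1]$: each nontrivial
subinterval of $I_0$ has an iterate equal to $I_0$ (see \cite{MS}). Since $f$ is
typical, the critical orbit is dense in $I_0$.

We keep the notation of Section~\ref{s2} and begin with two observations. First,
\begin{equation}\label{h0}
h(0)>0\,.
\end{equation}
Indeed, $h$ is positive at some iterated preimage of $0$. Starting there, make
jumps of positive probability. By (\ref{noskip}) none of them passes over $0$,
so we land on $0$ after some number $m$ of jumps, and $h(0)=\MM_1^mh(0)>0$.

Second, let $n(r)=\min\{k\ge1\mid |c_k|\le2r\}$. By $|c_k|=e^{o(k)}$ and
(\ref{bound}),
\begin{equation}\label{nr}
\lim_{r\to0}\frac{n(r)}{|\log r|}=\infty\,,\qquad
f^k(\supp\xi_k)\cap[-r,r]=\emptyset\quad\text{for }1\le k<n(r)\,.
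\end{equation}

\begin{proposition}\label{poles}
Each zero $z_0$ of $d$ with $|z_0|<e^{\chi/2}$ is a pole of
$\widehat C_{\psi,\varphi}$ for an open and dense set of pairs $(\psi,\varphi)$.
\end{proposition}

\begin{proof}
Neither $d$ nor $\widehat C_{\psi,\varphi}$ depends on $k_0$, so we may take
$k_0$ so large that $\sum_{k\ge1}|z_0|^k\hat r_k/|c_k|<1/2$. For bounded $u$, put
$[u]=\sup_{0<r\le20}r^{-1}\int_{-r}^r|u|\,dx$. The function $\LL^k(\xi_ku)$ has
$L^1$ norm at most $\hat r_k[u]$ and vanishes on $|x|<|c_k|/2$. Thus
$[\LL^k(\xi_ku)]\le2\hat r_k[u]/|c_k|$, and $\BB_{z_0}$ is injective on $H^\ell$.
Since $(1-\MM_z)^{-1}$ has a pole at $z_0$, so does $\RR(z)$.

Let $\Pi:H^\ell\to L^1$ be the leading Laurent coefficient of $\RR$ at $z_0$. We
have $\RR(z)\MM_z=\RR(z)-\BB_z$. If $u$ is smooth and vanishes near $0$, then
$\LL u$ is smooth and $\RR(z)u=u+z\RR(z)\LL u$. Hence, for such $u$,
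\begin{equation}\label{Pi}
\Pi\MM_{z_0}=\Pi\,,\qquad \Pi u=z_0\Pi\LL u\,.
\end{equation}
By (\ref{corr}), it suffices to show that the continuous bilinear form
$\int\varphi\,\Pi u_{z_0}(\psi)\,dx$ is not zero. Assume that it is zero. Since
$\Pi u_{z_0}(\psi)$ is supported in $I$, it vanishes for all $\psi$.

Let $\psi$ be supported in $(-r,r)$. The terms with $k=0$ in (\ref{uz}) add up to
$\MM_z(h\psi)$, and those with $1\le k<n(r)$ vanish. By (\ref{uzb}), the sum of
the others at $z_0$ has norm at most $e^{-n(r)\chi/2+o(n(r))}\|\psi\|_{C^\ell}$.
Using (\ref{h0}), (\ref{nr}) and (\ref{Pi}), we find that for every $A>0$ and all
small enough $r$,
\begin{equation}\label{flat}
\|\Pi v\|_{L^1}\le r^A\|v\|_{C^\ell}\,,\qquad\forall v\in C_c^\infty(-r,r)\,.
\end{equation}

Let $\Sigma\ne\emptyset$ be the support of the $L^1$-valued distribution $\Pi$.
By (\ref{Pi}), we have $\Sigma\subset\supp\xi_0$ and
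$f(\Sigma\setminus\{0\})\subset\Sigma$. Points outside $I$ escape to infinity, so
$\Sigma\subset I$. Again by (\ref{Pi}), if $x\in I\setminus\{0\}$ and
$f(x)\in\Sigma$, then $x\in\Sigma$.

We claim that $\Sigma$ contains the fixed point $p=b-1\in I_0$. Suppose first
that $\Sigma$ misses $I_0$. Every orbit in $(-b,b)$ enters $I_0$, so
$-b\in\Sigma\subset\{-b,b\}$. Near $-b$, the distribution $\Pi$ is then a
combination of derivatives at $-b$, of highest order $i$, say. Applying
(\ref{Pi}) to a function supported near $-b$ and vanishing there to order exactly
$i$, we get $z_0=(2b)^{i+1}$. This is impossible, because
$e^\chi\le\sup_I|f'|=2b$. So there is a point $y\in\Sigma\cap I_0$. If $y=c_j$
for some $j\ge1$, its forward orbit lies in $\Sigma$ and is dense in $I_0$.
Otherwise, all its iterated preimages in $I_0$ lie in $\Sigma$, and they are
dense by exactness. This proves the claim.

Let $g$ be the inverse branch of $f$ fixing $p$, and let $U\ni p$ be a small open
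interval which $g$ contracts into itself. Choose $u\in C_c^\infty(U)$ with
$\Pi u\ne0$. We shall pull $u$ back close to $0$ and contradict (\ref{flat}).

There is $A_0$ such that $|c_j-p|\ge e^{-A_0j}$ for all $j\ge1$. Indeed,
$c_j\ne p$, and if $|c_j-p|\le8^{-j}$ then $c_j,\dots,c_{2j}$ lie within $2^{-j}$
of $p$. As $f$ is typical and $\mu(\{p\})=0$, this happens only finitely often.
So all inverse branches of $f^n$ are defined on the disc $B(p,e^{-A_0n})$, where
they are uniformly bounded.

By (\ref{shrink}) in Appendix~\ref{appA}, the intervals
$f^m([-\lambda_0^{-m},\lambda_0^{-m}])$ have length bounded below. By exactness,
they cover $I_0$ after a bounded number of further iterates. So for all large $n$
there is a real point $y_n=O(\lambda_0^{-n})$ with $f^n(y_n)=p$. Let $\gamma_n$
be the inverse branch of $f^n$ with $\gamma_n(p)=y_n$. If $K$ is a large fixed
integer, the Cauchy estimate shows that $U_n=\gamma_n(g^{Kn}(U))$ lies within
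$O(\lambda_0^{-n})$ of $0$. Put $n'=(K+1)n$, and let
$v_n=|(f^{n'})'|\cdot u\circ f^{n'}$ on $U_n$ and $v_n=0$ elsewhere. Then
$\|v_n\|_{C^\ell}\le e^{O(n)}$, and $\Pi v_n=z_0^{n'}\Pi u$ by (\ref{Pi}). This
contradicts (\ref{flat}) for large $A$.
\end{proof}

\begin{proposition}\label{natcor}
The circle $|z|=e^{\chi/2}$ is a natural boundary of $\widehat C_{\psi,\varphi}$
for a residual set of pairs $(\psi,\varphi)$.
\end{proposition}

\begin{proof}
Fix $(q,\varrho,C)$ with $\varrho<e^{-\chi/2}$. By Lemma~\ref{polya}, it suffices
to show that the closed set of pairs for which $A_n=C_n(\psi,\varphi)$ satisfies
(\ref{rel}) has empty interior. Otherwise, by bilinearity, there are $\ell$ and
$C'$ such that
\begin{equation}\label{unif}
\Bigl|\sum_{n=0}^Nb_{N,n}C_n(\psi,\varphi)\Bigr|\le
C'\varrho^N\|\psi\|_{C^\ell}\|\varphi\|_{C^\ell}\,,\qquad\forall N,\psi,\varphi\,.
\end{equation}

There are infinitely many $N$ such that $|c_N-c_j|\ge N^{-3}$ for all
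$1\le j<N$. If not, then for every large $M$ the critical orbit would lie within
$\sum_{N>M}N^{-3}=O(M^{-2})$ of $\{c_1,\dots,c_M\}$, and its closure would have
measure zero. We let $N$ tend to infinity along such times.

Choose $\epsilon>0$ with $\varrho e^{(3\ell+1)\epsilon}<e^{-\chi/2}$, and then an
integer $J$ with $2C_qe^{-J\epsilon}<\varrho$. The function $y^{-1/2}$ is not a
polynomial on $(0,1)$. So there is an even $\eta\in C_c^\infty(-1,1)$ whose
moments of order less than $J$ vanish and such that $\int\eta(X^2)\,dX=1$. Set
$$
\psi_N(x)=\kappa(e^{\epsilon N}x)\,,\qquad
\varphi_N(y)=\eta(e^{2\epsilon N}(y-c_N))\,.
$$
By (\ref{mu}) and (\ref{nr}), the mass of $\psi_N\mu-\psi_Nh\,dx$ decays faster
than any exponential in $N$. So we may replace $C_n(\psi_N,\varphi_N)$ in
(\ref{unif}) by $\int\psi_Nh\cdot\varphi_N\circ f^n\,dx$.

Split this integral according to the components of $f^{-n}(B(c_N,N^{-3}))$. By
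the choice of $N$, for $n\le N$ they are all mapped univalently, with one
exception: for $n=N$, the component containing $0$ is mapped with degree two.

A univalent component which meets $\real$ corresponds to a real inverse branch
$\gamma$, and it contributes
$\int\varphi_N\cdot(\psi_Nh)\circ\gamma\cdot|\gamma'|\,dy$. By the Cauchy
estimates, each derivative of $\gamma$ is bounded by a power of $N$ on
$B(c_N,N^{-3}/2)$. Taylor's formula and the vanishing moments bound the
contribution by $e^{-J\epsilon N+o(N)}$. Altogether, these components contribute
at most $(2C_q)^Ne^{-J\epsilon N+o(N)}=O(\varrho^N)$ to the sum in (\ref{unif}).

In the exceptional component, write $x=e^{-\epsilon N}|D_N|^{-1/2}X$. For complex
$|X|\le2$, Lemma~\ref{bind} gives
$e^{2\epsilon N}(f^N(x)-c_N)=\pm X^2+o(1)$. By Rouch\'e's theorem, this disc
contains both preimages of each point of $\supp\varphi_N$. Since $b_{N,N}=1$, the
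contribution is
$$e^{-\epsilon N}|D_N|^{-1/2}(h(0)+o(1))\,.$$
By (\ref{h0}) and (\ref{unif}), we get
$e^{-N(\chi/2+\epsilon)+o(N)}=O(\varrho^Ne^{3\ell\epsilon N})$, contradicting the
choice of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
The function $d$ has countably many zeros, so the first claim follows from
Theorem~\ref{ext} and the two propositions. By ergodicity, the Ces\`aro means of
$C_n(\psi,\varphi)-\int\psi\,d\mu\int\varphi\,d\mu$ tend to zero. The generating
function of this sequence therefore has no pole at $1$. Its other singularities
are those of $\widehat C_{\psi,\varphi}$. So its radius of convergence is always
at least $R_*$, and it equals $R_*$ on the residual set.
\end{proof}

\appendix

\section{Uniform expansion along admissible words}\label{appA}

We prove Proposition~\ref{exp}. By (\ref{H}), the critical point belongs to the
Julia set $J(f)$, and $f$ is a Collet--Eckmann polynomial. Its filled Julia set
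is then $J(f)$, and components shrink exponentially (see \cite{PRS}): there are
$r_*>0$ and $\lambda_0>1$ such that, for $y\in J(f)$ and $n\ge1$,
\begin{equation}\label{shrink}
\text{each component of }f^{-n}(B(y,r_*))\text{ has diameter at most }
\lambda_0^{-n}\,.
\end{equation}

\begin{lemma}\label{free}
For each small $\delta>0$ there is $L\ge1$ with the following property. Let
$(x_j)$ be a bounded complex orbit of $f$ with $|x_j|\ge\delta$ for $0\le j<n$.
\begin{itemize}
\item[(a)] If $n=L$, then $|(f^n)'(x_0)|\ge3$.
\item[(b)] If $|x_n|\le8\delta$, then $|(f^n)'(x_0)|\ge2\sqrt\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $r_*$ by a smaller $r=r(\delta)$, we may assume that all the components
in (\ref{shrink}) have diameter less than $\delta$. Then $B(x_n,r)$ pulls back
univalently to $x_0$, and $|(f^n)'(x_0)|\ge r\lambda_0^n$. This gives (a).

For (b), we use Przytycki's shrinking neighbourhoods \cite{Pr}. Let $B_m$ be the
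disc about $0$ of radius $\delta^{1/3}(1+1/(m+1))$. We show by induction on
$m\le n$ that there is an inverse branch $\gamma_m$ of $f^m$ on $B_m$ with
$\gamma_m(x_n)=x_{n-m}$. Suppose that $\gamma_{m-1}$ exists and $\gamma_m$ does
not. Then $c_1\in\gamma_{m-1}(B_m)$, so $c_m\in B_m$ and
$\gamma_{m-1}'(c_m)=1/D_m$. The Koebe distortion theorem on
$B_m\subset B_{m-1}$ gives
$$
|c_m|^6/64\le\delta^2\le|x_{n-m}|^2=|\gamma_{m-1}(c_m)-\gamma_{m-1}(x_n)|
\le16(m+1)^8/|D_m|\,.
$$
By (\ref{H}), this bounds $m$ independently of $\delta$. For small $\delta$, that
contradicts $0<|c_m|\le2\delta^{1/3}$. So $\gamma_n$ exists. It takes values in
$B(0,2)$, hence $|\gamma_n'(x_n)|\le4\delta^{-1/3}$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp}]
The pairs $(s,x)$ with $|s|\le1$ and bounded $f_{t+s}$-orbit form a compact set.
So, for some $s_0>0$ and all $|s|\le s_0$, the map $f_{t+s}$ satisfies (a) with
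lower bound $2$, and it satisfies (b) for $n<L$ with lower bound $\sqrt\delta$.

Cut an admissible word after each letter $k>k_0$. Consider a piece made of
$n\ge0$ letters $1$ followed by such a $k$. We have $V_k\subset\{|x|\le8\delta\}$
and $\delta\ge r_k/4$. By (\ref{bound}), the derivative along the piece is at
least
$$
2^{\lfloor n/L\rfloor}(r_k/4)^{3/2}|D_k|
=2^{\lfloor n/L\rfloor}e^{k\chi/4+o(k)}\ge2^{n/L}e^{k\chi/5}\,,
$$
if $k_0$ is large. A final piece of $n$ letters $1$ has derivative at least
$2^{\lfloor n/L\rfloor}(2\delta)^L$. We may thus take
$\lambda=\min\{2^{1/L},e^{\chi/5}\}$. An unbounded real orbit of $f$ stays
outside $I$, where $|f'|\ge2$.
\end{proof}

\section{Ruelle's determinant for sums of contractions}\label{appB}

The next theorem is a version of the results of \cite{Ru90}. Since our branches
have arbitrarily small domains, we include a proof. It uses the triangular
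decomposition of Baladi and Tsujii \cite{BT}.

\begin{theorem}\label{ruelle}
Let $g_i:J_i\to\TT$ be countably many $C^\infty$ embeddings of compact arcs of a
circle $\TT$, with $|g_i'|\le\vartheta<1$. Let $G_i\in C^\infty(\TT)$ be
supported in $J_i$ and depend holomorphically on a parameter in a domain $U$.
Assume that, for every $\ell$,
$$\sum_i\sup_U\|G_i\|_{C^\ell}\,(1+\|g_i'\|_{C^\ell})^\ell<\infty\,.$$
Let $\MM u=\sum_iG_i\cdot u\circ g_i$. Expand $\MM^mu$ as a sum of terms
$G\cdot u\circ g$, and let $\tr^\flat\MM^m$ be the sum over these terms of
$\sum_{g(y)=y}G(y)/(1-g'(y))$.

Then, for all large $\ell$, the operator $\MM$ is bounded on $H^\ell$, with
essential spectral radius less than $1/2$. The function
$$\mathcal D(w)=\exp\Bigl(-\sum_{m\ge1}\frac{w^m}{m}\tr^\flat\MM^m\Bigr)$$
extends holomorphically to $\{|w|<2\}\times U$. The inverse $(1-w\MM)^{-1}$ is
meromorphic there, and it is singular exactly at the zeros of $\mathcal D$.
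\end{theorem}

\begin{proof}
The Leibniz rule and a change of variable give
$$
\|\MM u\|_{H^\ell}\le
\vartheta^{\ell-1/2}\sum_i\|G_i\|_\infty\,\|u\|_{H^\ell}
+C_\ell\|u\|_{C^{\ell-1}}\,.
$$
The inclusion $H^\ell\subset C^{\ell-1}$ is compact, so the essential norm of
$\MM$ is less than $1/2$ for large $\ell$.

Normalise $\TT=\real/2\pi\mathbb Z$, and let $\MM_{kn}$ be the $k$th Fourier
coefficient of $\MM(e^{iny})$. If $|k|\ge|n|$, the phase $ng_i(y)-ky$ has
derivative at least $(1-\vartheta)|k|$ in modulus. Integrating by parts, we get
$|\MM_{kn}|\le C_A(1+|k|)^{-A}$ for every $A$. So the entries with $|k|\ge|n|$
define a trace class operator $\KK$ on $H^\ell$, holomorphic in the parameter.

The operator $\NN=\MM-\KK$ strictly lowers frequencies, so each trigonometric
polynomial is annihilated by a power of $\NN$. The spectral projection of an
isolated nonzero eigenvalue of $\NN$ would thus vanish on a dense set. Hence the
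spectral radius of $\NN$ equals its essential spectral radius, and is less than
$1/2$. For $|w|<2$ we may write
$$1-w\MM=(1-w\NN)\bigl(1-w(1-w\NN)^{-1}\KK\bigr)\,.$$
All the remaining claims follow from Fredholm theory, once we check that
$\mathcal D(w)$ is the determinant of the second factor.

For small $w$, logarithmic differentiation shows that this determinant is
$\exp(-\sum_mw^m\tr(\MM^m-\NN^m)/m)$. The diagonal entries of $\NN^m$ vanish, so
$\tr(\MM^m-\NN^m)=\sum_n(\MM^m)_{nn}$. By Fourier inversion, a term
$G\cdot u\circ g$ contributes
$$
\sum_{n\in\mathbb Z}\frac1{2\pi}\int G(y)e^{in(g(y)-y)}\,dy
=\sum_{g(y)=y}\frac{G(y)}{1-g'(y)}\,.
$$
Two integrations by parts show that the double sum, over $n$ and over the terms,
converges absolutely. Therefore $\tr(\MM^m-\NN^m)=\tr^\flat\MM^m$.
\end{proof}

\end{document}
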